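\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
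\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Anisotropic groups]{On abstract homomorphisms of anisotropic orthogonal, unitary and exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a counterpart of the Borel--Tits conjecture for anisotropic groups over an arbitrary field $k$ of characteristic $0$. Let $G$ be an anisotropic absolutely almost simple $k$-group that is either a special orthogonal group or is split by a quadratic extension (the simply connected groups of types $\mathsf A_1$ and $\mathsf B_2$ excepted). We show that every finite-dimensional abstract representation of $G(k)$ in characteristic $0$ is, on the simply connected cover, the product of a standard representation and a commuting representation with noncentral kernel. Nothing is assumed about the Zariski closure of the image. The method is based on constructing a differential for the given representation, starting from subgroups isomorphic to $\SO_3$.
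\end{abstract}

\maketitle

\section{Introduction}

This paper describes the abstract representations of the groups of rational points of a large class of anisotropic groups. The class contains orthogonal groups, unitary groups, and groups of all five exceptional types, over any field of characteristic $0$. Our main result, Theorem \ref{T:main}, says that apart from a factor with noncentral kernel, these representations have the form that Borel and Tits predicted for isotropic groups.

For an algebraic group $G$ over a field $k$, let $G^+ \subset G(k)$ be the subgroup generated by the rational points of the unipotent radicals of parabolic $k$-subgroups. The conjecture \cite[8.19]{BT} may be phrased as follows.

\medskip
\noindent (BT)\quad \parbox{0.88\textwidth}{Let $k, k'$ be infinite fields and let $\rho \colon G(k) \to G'(k')$ be an abstract homomorphism such that $\rho(G^+)$ is Zariski-dense. Then there are a finite-dimensional commutative $k'$-algebra $A$ and a ring homomorphism $f \colon k \to A$ such that $\rho = \sigma \circ F$. Here $F \colon G(k) \to G(A)$ is induced by $f$, and $\sigma$ is a morphism of algebraic $k'$-groups, with $G(A)$ viewed as a $k'$-group by restriction of scalars.}
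\medskip

A homomorphism of the form $\sigma \circ F$ is called \emph{standard}.

\begin{remark}\label{R:example}
If $G$ is anisotropic, then $G^+$ is trivial and (BT) says nothing. Nor can one simply replace $G^+$ by $G(k)$. For $k = \Q(t)$, the entries of any matrix in $\SO_n(k)$ (for the sum of $n \geq 3$ squares) are regular at $t=0$. Evaluation at $0$ is then a surjection $\SO_n(k) \to \SO_n(\Q)$ with infinite kernel, which is not standard. A general statement must therefore allow for representations of proper quotients of $G(k)$.
\end{remark}

Borel and Tits \cite{BT} treated isotropic simple groups when the target is reductive. Non-reductive targets were studied by Tits \cite{Tits} over the real numbers, by Seitz \cite{Seitz}, and by Lifschitz and A.~Rapinchuk \cite{LR}. I.~Rapinchuk proved (BT) in characteristic $0$ for Chevalley groups of rank $\geq 2$ \cite{IR} and for groups $\mathrm{SL}_{n,D}$ with $n \geq 3$ \cite{IR1}. Rapinchuk and Ruiter \cite{RR} handled the quasi-split groups $\SU_{2n}(L,h)$ when the closure of the image has commutative unipotent radical. All of these arguments start from root subgroups.

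An anisotropic group in characteristic $0$ has no nontrivial unipotent elements, and much less is known. Over number fields, the superrigidity theorem of Margulis \cite[Ch.~VIII]{Mar} writes each representation as the product of an algebraic one and one with finite image. The work closest to ours is that of Weisfeiler. He described monomorphisms between forms of $\PGL_2$ \cite{W1}, homomorphisms from anisotropic groups over real closed fields to simple groups \cite{W2}, and isomorphisms between groups split by quadratic extensions \cite{W3}. Here we allow an arbitrary ground field of characteristic $0$ and an arbitrary linear target.

We write $\pi \colon \wt G \to G$ for the simply connected cover.

\begin{theorem}\label{T:main}
Let $k$ be a field of characteristic $0$, and let $G$ be an anisotropic absolutely almost simple $k$-group. Assume that either
\begin{enumerate}
\item[(a)] $G$ is the special orthogonal group of a quadratic form, or
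\item[(b)] $G$ splits over a quadratic extension of $k$ and is not simply connected of type $\mathsf A_1$ or $\mathsf B_2$.
\end{enumerate}
Let $K$ be an algebraically closed field of characteristic $0$ and let $\rho \colon G(k) \to \GL_m(K)$ be an abstract representation. Then there exist a finite-dimensional commutative $K$-algebra $A$, a ring homomorphism $f \colon k \to A$ with Zariski-dense image, a morphism of algebraic groups $\sigma \colon \wt G(A) \to \GL_m(K)$, and a representation $\rho_0$ of $\wt G(k)$ with noncentral kernel whose image commutes with that of $\sigma$, such that
\[
\rho(\pi(g)) = \sigma(F(g))\, \rho_0(g) \qquad \text{for all } g \in \wt G(k).
\]
The factors $\sigma \circ F$ and $\rho_0$ are uniquely determined by $\rho$.
\end{theorem}

Case (b) includes every anisotropic group $\SU_n(L,h)$ with $L/k$ quadratic and $n \geq 3$, and every anisotropic group of type $\mathsf G_2$. The factor $\rho_0$ plays the role of the factor with finite image in the theorem of Margulis. By Remark \ref{R:example} it cannot be omitted, and we do not classify such factors. It does not affect the following consequences.

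\begin{corollary}\label{C:main}
Let $G$ and $\rho$ be as in Theorem \ref{T:main}, and put $H = \ov{\rho(G(k))}$.
\begin{enumerate}
\item If $\wt G(k)$ has no proper noncentral normal subgroups, then $\rho \circ \pi$ is standard.
\item If every noncentral normal subgroup of $G(k)$ has dense image in $H$, then $\rho \circ \pi$ is standard up to a homomorphism into the center of $H$, which is finite.
\item If $H$ is connected, simple and adjoint and $\ker \rho$ is central, then $\rho$ is the composition of the map induced by a field embedding $k \to K$ and a central isogeny.
\item Let $\varphi \colon k \to K$ be an embedding, and let $V$ be a nontrivial irreducible algebraic representation of the $K$-group obtained from $G$ by $\varphi$. Then $H^1(G(k),V)$ is the space of derivations $k \to K$ along $\varphi$ if $V$ is the adjoint representation, and is $0$ otherwise.
\end{enumerate}
\end{corollary}

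Part (2) is the anisotropic version of (BT), and part (3) is that of the theorem of Borel and Tits. For $\SO_3(\mathbb R)$ acting on $\mathbb R^3$, the computation in (4) is familiar from the theory of scissors congruences \cite{DS}.

The proof goes as follows. In place of the algebraic ring of \cite{IR}, we construct a \emph{differential} of $\rho$, which is a homomorphism of $\Q$-Lie algebras $\Lie G \to \gl_m(K)$. For $G = \SO_3$, every element is a half-turn times a rotation about a fixed axis. A dimension count turns this into the statement that the relevant part of $\Lie H$ has an involution with abelian fixed algebra. That determines its structure, radical included, and the projective plane of half-turns then yields $f$. Next we show that the differentials of two copies of $\SO_3$ agree along a common torus. This is a Diophantine question, which we settle by finding a rational curve on an intersection of two quadrics. Finally we glue these differentials together. The use of the plane of half-turns is classical, and the use of tori split by a quadratic extension follows Weisfeiler \cite{W1, W3}.

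The paper is organized in the same order. Differentials are defined in \S\ref{S:diff}, the group $\SO_3$ is treated in \S\ref{S:so3}, and compatibility is proved in \S\ref{S:comp}. In \S\ref{S:rat} we give a rationality criterion for the existence of a differential, and in \S\ref{S:end} we verify it for all the groups in the theorem.

\medskip
\noindent {\sc Notations and conventions:} The fields $k$ and $K$ are as in Theorem \ref{T:main}. Topological terms refer to the Zariski topology, and a bar denotes closure. Lie algebras are denoted by the corresponding German letters. The Lie algebra $\g$ of a $k$-group $G$ is taken over $k$.

\section{Standard representations and differentials}\label{S:diff}

In this section we reformulate the main theorem. Throughout, $G$ is an absolutely almost simple $k$-group and $\rho \colon G(k) \to \GL_m(K)$ is an abstract representation.

A \emph{coefficient ring} is a finite-dimensional commutative $K$-algebra $A$ together with a ring homomorphism $f \colon k \to A$ whose image spans $A$. The closure of a $\Q$-subspace of $A$ is a $K$-subspace, so $f(k)$ is dense. Any two coefficient rings are quotients of a third, and we will enlarge $A$ without comment.

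For a smooth geometrically irreducible $k$-variety $Z$, we view $Z(A)$ as an irreducible $K$-variety and write $F \colon Z(k) \to Z(A)$ for the induced map. A dominant $k$-morphism of such varieties is generically smooth, so it remains dominant on $A$-points. Hence $F(Z(k))$ is dense if $Z$ is unirational. This applies to connected linear groups \cite[18.2]{Bor}.

The Lie algebra of $G(A)$ is $\g_A = \g \otimes_k A$. It is a product of algebras $\g_i \otimes_K A_i$, where the $\g_i$ are simple and the $A_i$ are the local factors of $A$. It is perfect, and its ideals have the form $\g \otimes I$ for ideals $I \subset A$. Every representation of $\g_A$ integrates to a morphism defined on $\wt G(A)$.

Let $E$ be a finite-dimensional $k$-vector space. An additive map $E \to \gl_m(K)$ is \emph{of finite type} if it factors through a $K$-linear map on $E \otimes_k A$ for some coefficient ring $A$. We denote that linear map by the same letter. It suffices to check this condition on the lines spanned by the vectors of a basis.

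\begin{definition}
Let $\delta \colon \g \to \gl_m(K)$ be a homomorphism of $\Q$-Lie algebras of finite type, and let $\sigma \colon \wt G(A) \to \GL_m(K)$ be the morphism integrating it. We call $\delta$ a \emph{differential} of $\rho$ if $\rho \circ \pi = \sigma \circ F$ on some noncentral normal subgroup of $\wt G(k)$.
\end{definition}

\begin{lemma}\label{L:diff}
Every noncentral normal subgroup of $\wt G(k)$ has dense image in $\wt G(A)$. A differential $\delta$ of $\rho$ is unique, takes values in $\Lie \ov{\rho(G(k))}$, and satisfies
\begin{equation}\label{E:equiv}
\Ad \rho(g)\, \delta(X) = \delta(\Ad(g) X) \qquad (g \in G(k),\ X \in \g).
\end{equation}
If a differential exists, then the conclusion of Theorem \ref{T:main} holds for $\rho$.
\end{lemma}

\begin{proof}
Let $N$ be a noncentral normal subgroup. Then $\ov{F(N)}$ is normal in $\wt G(A)$ and maps onto each simple quotient. So its Lie algebra is $\g \otimes I$ with $I$ contained in no maximal ideal, and $F(N)$ is dense. Two noncentral normal subgroups $N, N'$ are dense in $\wt G$, so $N \cap N' \supset [N,N']$ is again noncentral. Uniqueness follows, as does the assertion about values. Applying uniqueness to the conjugate of $\delta$ by $g$ gives \eqref{E:equiv}.

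By \eqref{E:equiv}, the element $\rho_0(g) = \sigma(F(g))^{-1} \rho(\pi(g))$ centralizes $\delta(\g)$, and hence the image of $\sigma$. So $\rho_0$ is a homomorphism, and its kernel is noncentral by definition. Conversely, any factorization as in the theorem provides a differential, so it is unique.
\end{proof}

For an absolutely almost simple $k$-subgroup $M \subset G$, we write $\delta_M$ for the differential of $\rho|_{M(k)}$, if it exists. By uniqueness,
\begin{equation}\label{E:conj}
\delta_{gMg^{-1}} = \Ad \rho(g) \circ \delta_M \circ \Ad(g)^{-1} \qquad (g \in G(k)).
\end{equation}

\begin{lemma}\label{L:line}
Two additive maps $\g \to \gl_m(K)$ that satisfy \eqref{E:equiv} and agree on a $k$-line are equal.
\end{lemma}

\begin{proof}
The sum of the $G(k)$-conjugates of the line is a nonzero invariant $k$-subspace, so it is $\g$.
\end{proof}

\section{The rotation group of a ternary form}\label{S:so3}

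We now construct the differential when $G = S = \SO(W)$, where $(W,q)$ is an anisotropic quadratic space of dimension $3$. Put $\Gamma = S(k)$. For a nonzero $y \in W$, let $T_y$ be the stabilizer of $y$ in $\Gamma$. Let $r_y \in T_y$ be the \emph{half-turn} about $y$, which acts as $-1$ on $y^\perp$. The groups $T_y$ are abelian and cover $\Gamma$, and the half-turns generate $\Gamma$.

Let $N$ be a normal subgroup of $\Gamma$, and set
\[
H_1 = \ov{\rho(N)}, \qquad \ft_y = \Lie \ov{\rho(T_y \cap N)}.
\]
The group $\Gamma$ acts on $\h_1$ through $\Ad \rho$.

\begin{lemma}\label{L:count}
For every $y$, there is a half-turn $r$ whose fixed algebra satisfies $\dim \h_1^{\,r} \leq \dim \ft_y$.
\end{lemma}

\begin{proof}
Every $g \in \Gamma$ can be written as $g = rt$ with $r$ a half-turn and $t \in T_y$. Indeed, if $gy = -y$ then $g$ is a half-turn, and otherwise $r_{y+gy}$ interchanges $y$ and $gy$. If $g \in N$, then $t \equiv r$ modulo $N$, so $t$ lies in $T' = \{ t \in T_y : t^2 \in N \}$.

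The quotient of $D = \ov{\rho(T')}$ by $\ov{\rho(T_y \cap N)}$ has exponent at most $2$, so it is finite. Thus $\dim D = \dim \ft_y$, and $H_1$ has finite index in $H_1 D$. The half-turns $r$ arising from elements of $N$ map into $H_1D$. In characteristic $0$, the elements of order at most $2$ in this group form finitely many $H_1^\circ$-conjugacy classes. So $H_1$ is covered by finitely many sets $\ov{C D}$, where $C$ is the class of some $\rho(r)$. For one of them,
\[
\dim H_1 \leq \dim C + \dim D = \dim H_1 - \dim \h_1^{\,r} + \dim \ft_y. \qedhere
\]
\end{proof}

The next lemma is a special case of the theory of $\fsl_2$-graded Lie algebras, which goes back to Tits \cite{TitsJ}.

\begin{lemma}\label{L:lie}
Let $\fl$ be a finite-dimensional perfect Lie algebra over $K$. Let $\theta$ be an automorphism with $\theta^2=1$ whose fixed algebra $\fl^\theta$ is abelian. Then $\fl \simeq \fsl_2 \otimes_K A$ for a commutative associative unital $K$-algebra $A$, and $\dim \fl^\theta = \dim A$.
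\end{lemma}

\begin{proof}
Choose a $\theta$-stable Levi subalgebra \cite{Taft}, with simple ideals $\fl_1, \dots, \fl_s$. No two of these are interchanged, since $\fl^\theta$ is abelian. The algebra $\fl_i^\theta$ is reductive and abelian, so its dimension is at most the rank of $\fl_i$. On the other hand, the fixed algebra of an involution has dimension at least the number of positive roots. Hence $\fl_i \simeq \fsl_2$, with a standard basis $e_i, h_i, f_i$ such that $\theta$ fixes $h_i$ and negates $e_i$ and $f_i$. Let $\alpha_i$ be the weight of $e_i$.

Since $\fl^\theta$ is abelian and contains the $h_i$, the map $\theta$ equals $-1$ on every weight space of nonzero weight. Let $v$ be a lowest weight vector of weight $\mu \neq 0$, and choose $i$ with $\mu(h_i) \neq 0$. Then $[e_i,v]$ is nonzero and fixed by $\theta$, so $\mu = -\alpha_i$. Thus, as a module for the Levi subalgebra,
\[
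\fl = \mathfrak c \oplus \bigoplus_i \fl_i \otimes A_i,
\]
where $\mathfrak c$ is trivial and the $A_i$ are multiplicity spaces. Also $h_i \otimes A_i = [f_i, e_i \otimes A_i]$ is contained in $\fl^\theta$.

By equivariance of the bracket, $[\fl_i \otimes A_i, \fl_j \otimes A_j] = 0$ for $i \neq j$, and on $\fl_i \otimes A_i$ we have
\[
[x \otimes a, y \otimes b] = [x,y] \otimes ab + \mathrm{tr}(xy)\, \langle a,b \rangle .
\]
Here $ab$ is a commutative product with unit, and $\langle a,b \rangle \in \mathfrak c$. Taking $x=y=h_i$ gives $\langle a,b\rangle = 0$. So $\bigoplus \fl_i \otimes A_i$ is an ideal. The quotient by it is solvable and perfect, so $\mathfrak c = 0$. The Jacobi identity for $h_i \otimes a$, $e_i \otimes b$, $h_i \otimes c$ gives $(ab)c = (bc)a$. We take $A = \prod A_i$.
\end{proof}

Nontrivial normal subgroups of $\Gamma$ are dense in $S$, so any two of them intersect nontrivially. From now on, we choose $N \neq 1$ so that $H_1$ is as small as possible. Then $H_1$ lies in the closure of the image of every nontrivial normal subgroup. Applying this to $N \cap \rho^{-1}(H_1^\circ)$ and to $[N,N]$, we see that $H_1$ is connected and perfect.

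\begin{proposition}\label{P:so3}
There are a coefficient ring $A$ and an isomorphism $\s_A \simeq \h_1$ under which each $g \in \Gamma$ acts on $\h_1$ as $F(g)$. The resulting map $\delta_S \colon \s \to \h_1$ is a differential of $\rho$.
\end{proposition}

\begin{proof}
\emph{Step 1: the structure of $\h_1$.} Choose $y$ with $\dim \ft_y$ minimal, and let $r = r_x$ be given by Lemma \ref{L:count}. Since $\ft_x \subset \h_1^{\,r}$, minimality forces $\h_1^{\,r} = \ft_x$, which is abelian. By Lemma \ref{L:lie}, we may write $\h_1 = \fsl_2 \otimes A$, and $\dim \ft_y \geq \dim A$ for every $y$.

\emph{Step 2: $\Gamma$ acts $A$-linearly.} The semisimple quotient of $\h_1$ is $\fsl_2^{\,s}$, where $s$ is the number of local factors of $A$. Every automorphism of $\fsl_2^{\,s}$ of order at most $2$ fixes a subspace of dimension at least $s$. We apply Lemma \ref{L:count} to the representation of $\Gamma$ on this quotient. It shows that the image of $\ft_y$ is an abelian subalgebra of dimension at least $s$. That image is therefore a sum of $s$ lines, one in each factor. It is fixed pointwise by $T_y$, so $T_y$ preserves each factor.

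We thus obtain homomorphisms $\rho_i \colon \Gamma \to \PGL_2(K)$ for $1 \leq i \leq s$. They are injective by the choice of $N$. In particular $\rho_i(r_y)$ is a nontrivial involution, so the $i$-th line above is a Cartan subalgebra.

The abelian algebraic Lie algebra $\ft_y$ therefore contains a semisimple element with nonzero image in every factor. The centralizer of such an element is a free $A$-module of rank one. By Step 1, it equals $\ft_y$. An automorphism of $\fsl_2 \otimes A$ is semilinear with respect to an automorphism of the centroid $A$. Since $T_y$ fixes $\ft_y$ pointwise, it acts $A$-linearly. Hence so does $\Gamma$.

\emph{Step 3: the ring homomorphism.} We may treat the local factors of $A$ separately, so assume that $A$ is local. Then $\Gamma$ acts on the free module $\h_1 \simeq A^3$ by rotations of its Killing form, and it acts faithfully modulo the maximal ideal. For a point $x$ of the projective plane $\mathbb P(W)$, the element $r_x$ acts as the half-turn about a nondegenerate free summand $\hat x$ of rank one.

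By faithfulness, $x \neq z$ implies that $\hat x$ and $\hat z$ differ modulo the maximal ideal. Two points are orthogonal exactly when their half-turns are distinct and commute. So $x \perp z$ implies $\hat x \perp \hat z$, and the converse holds even modulo the maximal ideal. Consequently, the assignments $x \mapsto \hat x$ and $z^\perp \mapsto \hat z^\perp$ take points and lines of $\mathbb P(W)$ to points and lines over $A$, and they preserve incidence. Distinctness and non-incidence persist after reduction.

The ruler constructions for sums and products only join distinct points and intersect distinct lines. They therefore apply verbatim (cf.\ \cite{Kl}). Take an orthogonal basis $e_1,e_2,e_3$ of $W$ and suitably scaled generators of the $\hat e_i$. In these bases we get
\[
x = (a_1:a_2:a_3) \quad \Longrightarrow \quad \hat x = (f(a_1):f(a_2):f(a_3))
\]
for a ring homomorphism $f \colon k \to A$. The relations $e_i+e_j \perp q(e_j)e_i - q(e_i)e_j$ show that the Killing form is proportional to $q \otimes_k A$. So half-turns, and hence all elements of $\Gamma$, act through $F \colon \Gamma \to S(A)$.

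\emph{Step 4.} For general $A$, we have now identified $\Ad H_1$ with $S(A)$ and $\h_1$ with $\s_A$. Since $F(N)$ is dense, $f(k)$ spans $A$. Let $\sigma \colon \wt S(A) \to H_1$ integrate the isomorphism of Lie algebras. The map $g \mapsto \sigma(F(g))^{-1}\rho(\pi(g))$ is a homomorphism from $\wt S(k)$ to the centralizer of $H_1$. It sends the infinite group $\pi^{-1}(N)$ into the finite center of $H_1$. So its kernel is noncentral.
\end{proof}

\section{Compatibility of the differentials}\label{S:comp}

In this section, $G$ is an anisotropic absolutely almost simple $k$-group. By a \emph{rotation subgroup} we mean a $k$-subgroup isomorphic to $\SO(W)$ with $\dim W = 3$. Our aim is to show that the differentials of different rotation subgroups agree wherever both are defined. Each of them is read off from a normal subgroup, so we need these normal subgroups to have enough elements in common.

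\begin{lemma}\label{L:curve}
Let $S, S'$ be rotation subgroups with a common maximal torus $T$, and let $N \subset S(k)$ and $N' \subset S'(k)$ be nontrivial normal subgroups. Then there is a nonconstant $k$-rational map $\gamma \colon \mathbb A^1 \dashrightarrow T$ such that $\gamma(\tau) \in N \cap N'$ for all but finitely many $\tau \in k$.
\end{lemma}

\begin{proof}
Write $S(k) = Q^\times/k^\times$ for a quaternion division algebra $Q$, and $T(k) = k(u)^\times/k^\times$, where $u$ is pure and $u^2 = d$. We claim that
\begin{equation}\label{E:proj}
\text{if $p$ is pure, $p \perp u$, $\mu \in k$ and $1 + \mu u + p \in N$, then $(1+\mu u)^2 \in N$.}
\end{equation}
Put $z = 1+\mu u$. Then $(z+p)(zu)^{-1} = u^{-1} + p(zu)^{-1}$ is pure, so it has order $2$ in $S(k)$. Hence $(zu)^2 = dz^2$ lies in $N$, which proves the claim.

Since $N$ is dense, \eqref{E:proj} applied to an axis orthogonal to $u$ gives an element $1+w \in N$ with $w$ pure, nonzero and orthogonal to $u$. By the Skolem--Noether theorem, $1+y \in N$ for all pure $y$ with $y^2 = w^2$. For $y = \mu u + xw$ with $x \in k(u)$, we have $y^2 = d\mu^2 + \mathrm{N}(x) w^2$, where $\mathrm N$ is the norm of $k(u)/k$. Put $\alpha = d/w^2$. By \eqref{E:proj}, $(1+\mu u)^2 \in N$ whenever $1 - \alpha \mu^2$ is a norm from $k(u)$. In the same way, there is $\alpha' \in k^\times$ such that $(1+\mu u)^2 \in N'$ whenever $1-\alpha'\mu^2$ is a norm from $k(u)$.

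Now set $\mu = 2s/(1+\alpha s^2)$. Then $1-\alpha\mu^2$ is a square, and
\[
(1+\alpha s^2)^2(1-\alpha'\mu^2) = 1+\beta s^2+\alpha^2s^4, \qquad \beta = 2\alpha-4\alpha'.
\]
Following Fermat's method for quartics, put $c = (\beta+d\tau^2)/2$ and $s = 2d\tau/(c^2-\alpha^2-d)$. Direct expansion gives
\[
1+\beta s^2+\alpha^2s^4 = (1+cs^2)^2 - d(\tau s+s^2)^2,
\]
which is a norm. Since $\mu$ is a nonconstant rational function of $\tau$, we can take $\gamma(\tau) = (1+\mu u)^2$.
\end{proof}

\begin{proposition}\label{P:comp}
For any representation $\rho$ of $G(k)$ and any rotation subgroups $S, S'$, the maps $\delta_S$ and $\delta_{S'}$ agree on $\s \cap \s'$.
\end{proposition}

\begin{proof}
A nonzero element of $\s \cap \s'$ spans the Lie algebra of a common maximal torus $T$. Let $N$, $A$ and $\sigma$ be as in Proposition \ref{P:so3} for $S$, and let $\wt T$ be the preimage of $T$ in $\wt S$. Squaring on $\wt T$ factors through $T$. So there is a morphism $\lambda \colon T(A) \to \GL_m(K)$ with $\lambda(\pi(x)) = \sigma(x^2)$, and its tangent map is $2\delta_S$.

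For $t \in T(k) \cap N$, the element $\rho(t)$ lies in $H_1 = \sigma(\wt S(A))$ and acts on $\s_A$ as $F(t)$. Therefore $\rho(t)^2 = \lambda(F(t))$. Define $N'$ and $\lambda'$ similarly for $S'$, and pass to a common coefficient ring. Then $\lambda$ and $\lambda'$ agree on $F(T(k) \cap N \cap N')$. This set is dense in $T(A)$ by Lemma \ref{L:curve}, since $\gamma$ is dominant. Hence $\lambda = \lambda'$.
\end{proof}

We call $X \in \g$ \emph{special} if it lies in the Lie algebra of a rotation subgroup $S$, and we then put $\delta_0(X) = \delta_S(X)$. By Proposition \ref{P:comp} this does not depend on $S$, and by \eqref{E:conj} it satisfies \eqref{E:equiv}.

\section{Rationality and a criterion for the existence of a differential}\label{S:rat}

We keep the notation of \S\ref{S:comp}. Call a map $\psi \colon G(k) \to \gl_m(K)$ \emph{rational} if there are a coefficient ring $A$, a dense open $k$-subvariety $U \subset G$, and a morphism $\Psi \colon U(A) \to \gl_m(K)$ such that $\psi = \Psi \circ F$ on $U(k)$.

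\begin{proposition}\label{P:crit}
Let $S \subset G$ be a rotation subgroup. Suppose that for each $X \in \s$, the map $g \mapsto \Ad\rho(g)\,\delta_S(X)$ is rational. Then $\rho$ has a differential, and it extends $\delta_S$.
\end{proposition}

\begin{proof}
Let $\h$ be the $K$-span of all the elements $\Ad\rho(g)\,\delta_S(X)$. It is an ideal of $\Lie\ov{\rho(G(k))}$. It is perfect, being spanned by perfect subalgebras. Choose finitely many $X$ such that the $\delta_S(X)$ span $\delta_S(\s)$ over $K$. Choose $A$ and $U$ that serve for all of them and for $\delta_S$, and let $\Psi_X$ be the corresponding morphisms.

Let $\mathcal G \subset G(A) \times \GL(\h)$ be the closure of the group of pairs $(F(g), \Ad\rho(g)|_{\h})$. It maps onto $G(A)$. By density, $\eta\,\delta_S(X) = \Psi_X(x)$ for all $(x,\eta) \in \mathcal G$ with $x \in U(A)$. Suppose that $(1,\nu) \in \mathcal G$. Comparing $(x,\eta)$ with $(x,\eta\nu)$ shows that $\nu$ fixes $\delta_S(\s)$. Such elements form a normal subgroup of $\mathcal G$, so they fix all of $\h$. Thus $\mathcal G$ is the graph of a morphism $\theta \colon G(A) \to \mathrm{Aut}(\h)$, and
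\[
\Ad\rho(g)|_\h = \theta(F(g)) \qquad (g \in G(k)).
\]

Restrict this identity to the normal subgroup of $\wt S(k)$ on which $\rho$ is standard. By Lemma \ref{L:diff}, we get $d\theta(X) = \ad \delta_S(X)$ for $X \in \s_A$. Taking conjugates gives $d\theta(\g_A) = \ad \h$. The kernel of $d\theta$ has the form $\g \otimes I$. Then $\delta_S(\s \otimes I)$ is central in $\h$, and so it vanishes, because $\s \otimes I = [\s_A, \s \otimes I]$. Replacing $A$ by $A/I$, we find that $\h$ is a perfect central extension of $\g_A$, split over $\s_A$ by $\delta_S$.

By Kassel's theorem \cite{Ka}, applied to each local factor of $A$, the universal central extension of $\g_A$ has kernel $\Omega^1_{A/K}/dA$. Its cocycle is $(x \otimes a, y \otimes b) \mapsto \kappa(x,y)\,a\,db$, where $\kappa$ is the Killing form. Choose $x \in \s_A$ with $\kappa(x,x)=1$. This is possible because units of $A$ are squares. The commutator of lifts of $ax$ and $bx$ is then the class of $a\,db$, and these classes span the kernel. In $\h$, however, the lifts $\delta_S(ax)$ and $\delta_S(bx)$ commute. Hence $\h \to \g_A$ is an isomorphism.

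Let $\delta$ be the inverse isomorphism, and let $\sigma$ integrate it. Then $\delta$ extends $\delta_S$. For $g \in \wt G(k)$, the elements $\rho(\pi(g))$ and $\sigma(F(g))$ act in the same way on $\h$. So $g \mapsto \sigma(F(g))^{-1}\rho(\pi(g))$ is a homomorphism. It kills the image of a noncentral normal subgroup of $\wt S(k)$, so its kernel is noncentral.
\end{proof}

The following consequence lets us pass from a large subgroup to the whole group.

\begin{lemma}\label{L:glue}
Let $M \subset G$ be an absolutely almost simple $k$-subgroup. Assume that $\delta_M$ exists and extends $\delta_S$ for some rotation subgroup $S \subset M$. Suppose there is a dense open $k$-subvariety $U \subset G$ such that, for all $g \in U(k)$, the space $\m \cap \Ad(g)\m$ is nonzero and $\delta_M = \delta_{gMg^{-1}}$ on it. Then $\rho$ has a differential, and it extends $\delta_M$.
\end{lemma}

\begin{proof}
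Shrinking $U$, we may assume that $\m \cap \Ad(g)\m$ has constant dimension on $U$. The span of these spaces for $g \in U(k)$ is invariant under $M$, because for fixed $g \in U(k)$ we have $hg \in U$ for a dense set of $h \in M(k)$. So the span is $\m$, and we can choose $g_1,\dots,g_l \in U(k)$ for which the spaces already span $\m$.

For $x$ in a neighborhood of $1$ in $G$, the spaces $\m \cap \Ad(x^{-1}g_i)\m$ form vector bundles whose sum maps onto $\m$. So for $X \in \m$ we can write $X = \sum X_i(x)$, where $X_i$ is a $k$-rational section of the $i$-th bundle. By the hypothesis and \eqref{E:conj},
\[
\Ad\rho(x)\,\delta_M(X) = \sum_i \Ad\rho(g_i)\,\delta_M\big(\Ad(g_i^{-1}x)X_i(x)\big).
\]
The right side is a rational function of $x$, since $\delta_M$ is of finite type. Now apply Proposition \ref{P:crit} and Lemma \ref{L:line}.
\end{proof}

\section{Conclusion of the proof}\label{S:end}

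By Lemma \ref{L:diff}, it remains to show that $\rho$ has a differential for each group in Theorem \ref{T:main}.

\subsection{Orthogonal and unitary groups}

Let $\Delta$ be $k$, a quadratic extension of $k$, or a quaternion division algebra over $k$, with its canonical involution. Let $V$ be a right $\Delta$-space of dimension $n \geq 3$ with an anisotropic hermitian form $h$, linear in the second variable. Put $G = \SU(V,h)$, which is $\SO(V,h)$ when $\Delta = k$; in that case we assume $n \neq 4$. For $u,v \in V$, define $u \wedge v \in \mathrm{End}_\Delta(V)$ by
\[
(u \wedge v)(x) = u\,h(v,x) - v\,h(u,x).
\]

\begin{proposition}\label{P:classical}
The representation $\rho$ has a differential $\delta$. If $u \perp v$, then $u \wedge v$ is special and $\delta(u \wedge v) = \delta_0(u \wedge v)$.
\end{proposition}

\begin{proof}
Call a $k$-subspace $W \subset V$ \emph{real} if $h(W,W) \subset k$. A real space $W$ of dimension $3$ defines a rotation subgroup $\SO(W) \subset G$, whose Lie algebra consists of the $u \wedge v$ with $u,v \in W$ orthogonal. Since $n \geq 3$, any orthogonal pair lies in such a $W$. So we may put $\beta(u,v) = \delta_0(u \wedge v)$ for $u \perp v$.

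\emph{Step 1: for $u \neq 0$, the map $\phi = \beta(u,\cdot)$ is additive on $u^\perp$.} If $v,v' \in u^\perp$ and $h(v,v') \in k$, then $u,v,v'$ lie in a real space of dimension $3$. Hence the defect
\[
D(v,v') = \phi(v+v')-\phi(v)-\phi(v')
\]
vanishes. We now use a device from the theory of orthogonally additive maps. Let $v,v'$ lie on one $\Delta$-line in $u^\perp$. On a $\Delta$-line orthogonal to it and to $u$, choose $w,w'$ with $h(w,w') = -h(v,v')$. Then $v+w \perp v'+w'$, and expanding $D(v+w,v'+w')=0$ gives $D(v,v') = -D(w,w')$. The same $w,w'$ serve for $-v,-v'$. Since $\phi$ is odd, we get $D(v,v') = D(-v,-v') = -D(v,v')$, so $D(v,v')=0$. Thus $\phi$ is additive on each $\Delta$-line. In general, write $v' = v\lambda + w$ with $w \perp v$. Then
\[
\phi(v+v') = \phi(v+v\lambda)+\phi(w) = \phi(v)+\phi(v\lambda)+\phi(w) = \phi(v)+\phi(v').
\]
By antisymmetry, $\beta$ is also additive in its first variable.

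\emph{Step 2: a formula for $\beta$.} Fix an orthogonal basis $e_1,\dots,e_n$ of $V$. By Step 1, $\beta$ induces an additive map on $e_l\Delta \otimes_k e_l^\perp$ for each $l$. This map is of finite type, as one sees on the lines spanned by decomposable tensors. So for a suitable $A$, the restriction of $\beta$ to $e_l\Delta \times e_l^\perp$ is a $K$-bilinear function of $F(u)$ and $F(w)$.

Next let $u \perp w$ both lie in the plane $P_{ij} = e_i\Delta+e_j\Delta$, and choose $l \neq i,j$. In the real space spanned by $e_l,u,w$ we have $[e_l \wedge u, e_l \wedge w] = -h(e_l,e_l)\, u \wedge w$. Hence
\[
\beta(u,w) = -\big[\beta(e_l/h(e_l,e_l),u),\ \beta(e_l,w)\big],
\]
which is again bilinear in $F(u)$ and $F(w)$.

Finally, let $u \neq 0$ and $w \perp u$ be arbitrary, with components $u_i, w_i \in e_i\Delta$. For $i \neq j$, put
\[
w_{ij} = \big(w_i\,h(u_j,u_j) - u_j\,h(u_i,w_i)\big)/h(u,u).
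\]
Then $w_{ij} \in P_{ij} \cap u^\perp$. The same expression vanishes for $i=j$, and summing over all $i,j$ gives $\sum_{i \neq j} w_{ij} = w$. By Step 1,
\[
\beta(u,w) = \sum_{i \neq j}\Big(\beta(u_i+u_j,w_{ij}) + \sum_{l \neq i,j}\beta(u_l,w_{ij})\Big).
\]
Every term is of one of the two kinds already considered.

It follows that $\Ad\rho(g)\,\beta(u,w) = \beta(gu,gw)$ is a rational function of $g$. Proposition \ref{P:crit} now applies to every $\SO(W)$, and by uniqueness it gives the same differential for all $W$.
\end{proof}

This proves Theorem \ref{T:main} in case (a). It also settles types $\mathsf A_1$ and $\mathsf B_2$ in case (b), where $G$ is adjoint and hence orthogonal. In the rest of case (b), we may replace $\rho$ by $\rho \circ \pi$ and assume that $G$ is simply connected. For type $\mathsf C_n$ with $n \geq 3$, we then have $G = \SU(V,h)$ with $\Delta$ a quaternion algebra, so this type is settled as well.

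\subsection{Simply laced groups}

From now on, $G$ is simply connected, anisotropic, and split by $L = k(\sqrt d)$. Let $\iota$ be the nontrivial automorphism of $L/k$. For a Borel subgroup $B$ of $G_L$, the $k$-group $T = B \cap \iota(B)$ has trivial unipotent radical. So it is a maximal $k$-torus split by $L$, and $\iota$ acts on its characters by $-1$. Following \cite{W3}, we call such tori \emph{admissible}. Every symmetric closed set of roots of $T$ defines a $k$-subgroup.

For a root $\alpha$, let $G_\alpha$ be the corresponding subgroup of type $\mathsf A_1$. Its Lie algebra is $\ft_\alpha \oplus \mathfrak p_\alpha$. Here $\ft_\alpha = k\sqrt d\,H_\alpha$, where $H_\alpha$ is the coroot, and $\mathfrak p_\alpha$ consists of the elements $Y+\iota(Y)$ with $Y$ in the $\alpha$-root space of $\g_L$. The space $\mathfrak p_\alpha$ generates $\Lie G_\alpha$ as a Lie ring.

A \emph{root element} of $\g$ is an element $Y+\iota(Y)$, where $Y \in \g_L$ is a long root vector. The line $LY$ is stable under some Borel subgroup $B$ of $G_L$. So every root element lies in $\mathfrak p_\alpha$ for some admissible torus and some long root $\alpha$. We will prove the following statement for all the remaining types.
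\[
(*) \qquad \text{$\rho$ has a differential $\delta$; every root element $X$ is special, and $\delta(X) = \delta_0(X)$.}
\]
In type $\mathsf A_2$ we have $G = \SU_3(L,h)$, and the root elements are the $u \wedge v$ with $u \perp v$. So $(*)$ holds by Proposition \ref{P:classical}.

\begin{proposition}\label{P:ADE}
Statement $(*)$ holds if $G$ is simply laced of rank at least $2$.
\end{proposition}

\begin{proof}
Fix an admissible torus $T$. Every root lies in a subsystem of type $\mathsf A_2$. The corresponding subgroup $M$ is a group $\SU_3$, so it satisfies $(*)$. Hence $\delta_M$ equals $\delta_0$ on $\mathfrak p_\alpha$. It follows that the restriction of $\delta_M$ to $\Lie G_\alpha$ does not depend on the choice of $M$; call it $\delta_\alpha$.

If $\alpha+\beta$ is a root, then working in the subgroup of type $\mathsf A_2$ defined by $\alpha$ and $\beta$ gives
\[
\delta_{\alpha+\beta}(c\sqrt d\,H_{\alpha+\beta}) = \delta_\alpha(c\sqrt d\,H_\alpha)+\delta_\beta(c\sqrt d\,H_\beta) \qquad (c \in k).
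\]
By induction on height, there is a unique additive map $\phi_T \colon \g \to \gl_m(K)$ extending all the $\delta_\alpha$. It is of finite type, and it agrees with $\delta_M$ for every subsystem subgroup $M$ of type $\mathsf A_2$ relative to $T$.

We claim that $\phi_T$ does not depend on $T$. Any two Borel subgroups of $G_L$ are joined by a gallery. So it suffices to compare the tori $T, T'$ of two adjacent Borel subgroups. In that case $G_\gamma T = G_{\gamma'}T'$ for roots $\gamma$ of $T$ and $\gamma'$ of $T'$. Let $\beta'$ be any root of $T'$. There are two cases.

If $\beta'$ is orthogonal to $\gamma'$, then $G_{\beta'}$ centralizes $G_\gamma$. It is then also a root subgroup for $T$, with the same space $\mathfrak p_{\beta'}$. Otherwise, $G_{\beta'}$ and $G_{\gamma'}$ lie in a common subsystem subgroup $M$ of type $\mathsf A_2$. This $M$ is normalized by $G_{\gamma'}T'$, so it is a subsystem subgroup for $T$ as well. In both cases $\phi_T = \phi_{T'}$ on $\Lie G_{\beta'}$, and the claim follows.

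The common map $\phi$ therefore satisfies \eqref{E:equiv}. Take a rotation subgroup $S = \SO(W)$ inside one of the groups $M$. For $X \in \s$, the function $\Ad\rho(g)\,\delta_S(X) = \phi(\Ad(g)X)$ is rational. By Proposition \ref{P:crit}, $\rho$ has a differential, and by Lemma \ref{L:line} it equals $\phi$.
\end{proof}

\subsection{The remaining types}

\begin{proposition}
Statement $(*)$ holds if $G$ is of type $\mathsf B_n$ $(n \geq 3)$, $\mathsf G_2$ or $\mathsf F_4$.
\end{proposition}

\begin{proof}
We treat the types in the order listed. Given an admissible torus, let $M$ be a subsystem subgroup of type $\mathsf D_n$, $\mathsf A_2$ or $\mathsf B_4$, respectively. It contains all the long root subgroups. It satisfies $(*)$, by Proposition \ref{P:ADE} in the first two cases and by the first case in the third.

For $g$ in a dense open subset of $G$, the group $M' = M \cap gMg^{-1}$ is the stabilizer of two points of $G/M$ in general position. Over $L$, it is described as follows (see \cite{SV} for the exceptional groups).
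\begin{itemize}
\item In type $\mathsf B_n$, it is the stabilizer in split $\Spin_{2n}$ of a non-isotropic vector. This is split $\Spin_{2n-1}$.
\item In type $\mathsf G_2$, it is the stabilizer in $\mathrm{SL}_3$ of a vector and a covector with nonzero pairing. This is $\mathrm{SL}_2$.
\item In type $\mathsf F_4$, the points of $G/M$ are the primitive idempotents of the split Albert algebra. The group $M'$ is the stabilizer in split $\Spin_9$ of a non-isotropic spinor. This is split $\Spin_7$, embedded in $\Spin_8$ as the stabilizer of a half-spinor.
\end{itemize}
In each case, $M'$ is absolutely almost simple and split by $L$, and its long root subgroups are long root subgroups of $G$.

So for $g \in G(k)$ in this open set, $\m'$ contains a $k$-line of root elements. These are root elements for both $M$ and $gMg^{-1}$. By $(*)$, the maps $\delta_M$ and $\delta_{gMg^{-1}}$ both equal $\delta_0$ on this line. By Lemma \ref{L:line}, they agree on $\m'$. The same lemma shows that $\delta_M$ extends $\delta_S$ whenever $S \subset M$ is a rotation subgroup and $\s$ contains a nonzero root element. Such subgroups exist inside the root subgroups of type $\mathsf A_2$.

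Lemma \ref{L:glue} now gives a differential of $\rho$ extending $\delta_M$. By uniqueness, it is the same for all admissible tori. Every root element lies in $\m$ for some admissible torus, so $(*)$ follows.
\end{proof}

This completes the proof of Theorem \ref{T:main}.

\subsection{Proof of Corollary \ref{C:main}}

Part (1) is immediate. For the other parts, put $N = \ker\rho_0$. By Lemma \ref{L:diff}, $\pi(N)$ is normal in $G(k)$, and $\rho(\pi(N))$ is dense in $\sigma(\wt G(A))$.

(2) The hypothesis gives $H = \sigma(\wt G(A))$. The Lie algebra of this group has the form $\g \otimes A/I$, which has trivial center. So the center of $H$ is finite, and it contains the image of $\rho_0$.

(3) Since $\ker \rho$ is central, $\sigma$ is nontrivial. The span of $\delta(\g)$ is thus a nonzero ideal of the simple algebra $\Lie H$, and it is isomorphic to $\g \otimes A/I$. Hence $A/I = K$. Since $H$ is adjoint, the assertion follows from \eqref{E:equiv}.

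(4) A cocycle defines a representation $\rho$ on an extension $E$ of the trivial module $K$ by $V$. By the density of $F(N)$, the morphism $\sigma$ preserves $V$ and acts trivially on $E/V$, and $\sigma \circ F = \rho \circ \pi$ on $V$. So $\rho_0(g)-1$ is a $\sigma$-equivariant map $K \to V$, and hence is zero. Thus the restriction of $E$ to $\wt G(k)$ comes from a $\g_A$-module.

We may assume that $A$ is local, with maximal ideal $J$ and residual embedding $\varphi$, since the other local factors act trivially. Then
\[
H^1(\g_A,V) = \Hom_{\g_K}(\g_K \otimes J/J^2, V).
\]
This vanishes unless $V$ is the adjoint representation. In that case each class is pulled back along a homomorphism $A \to K[\varepsilon]$, so it is the class attached to a derivation $\partial \colon k \to K$.

Restriction from $G(k)$ to $\wt G(k)$ is injective on $H^1$, because $\pi(\wt G(k))$ is a normal subgroup with no invariants in $V$. Finally, if $\partial \neq 0$, then $G(k)$ has dense image in $G(K[\varepsilon])$, so the class attached to $\partial$ is nonzero. \qed

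\end{document}
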